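\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amscd}
\usepackage{enumerate}

\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem*{quest}{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title[Weibel's conjecture for PI rings]{On the Cartan map in negative degrees and Weibel's conjecture for PI rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Weibel's $K$-dimension conjecture for rings with a polynomial identity. If such a ring $R$ is right Noetherian or affine over a field and has Krull dimension $d$, or more generally if it has valuative dimension $d$, then $K_{-n}(R)=0$ for $n>d$ and $R$ is $K_{-d}$-regular. This applies to crossed products and Hopf-Galois extensions with singular coinvariants. The argument is ring-theoretic. For commutative rings it gives a short proof of the theorem of Kerz, Strunk and Tamme which needs neither pro-cdh descent nor flattening.
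\end{abstract}

\maketitle
\let\le=\leqslant  \let\leq=\leqslant
\let\ge=\geqslant  \let\geq=\geqslant

\section{Introduction}

\subsection{The Cartan map}\label{MainIntro}
For a right Noetherian ring $A$, the Cartan map $c_i:K_i(A)\to\mathcal{G}_i(A)$ compares the $K$-theory of finitely generated projective modules with that of all finitely generated modules. It is bijective when $A$ is regular. Ardakov and Wadsley \cite{AW} studied it for a Hopf-Galois extension $B\subset A$ over a finite dimensional Hopf algebra $H$. They showed that its kernel and cokernel have bounded exponent for $i\geq 0$, provided that $B$ is regular and the Cartan map of $H$ is injective, and they asked how far the hypothesis on $B$ can be weakened.

The Cartan map also exists for $i<0$. Here $\mathcal{G}_i(A)=0$ by a theorem of Schlichting \cite{Sch}, so the kernel of $c_i$ is the whole of Bass's group $K_i(A)$. The basic problem is to decide in how many negative degrees the singularities of $A$ can make this group nonzero. We solve it for extensions of commutative rings, and more generally of rings with a polynomial identity (PI rings), without any assumption of regularity.

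\begin{thm} Let $B$ be a right Noetherian PI ring of finite Krull dimension $d$. Let $A$ be a crossed product of $B$ with a finite group, or a right $H$-Galois extension of $B$ for a finite dimensional Hopf algebra $H$.
\begin{enumerate}[{(}a{)}]
\item For all $i<-d$ we have $K_i(A)=0$, so $c_i$ is bijective.
\item In the second case, let $\CC$ be the exact category of finitely generated $A$-modules that are projective over $B$. If $m$ times the class of the trivial module lies in the image of $K_0(H)\to\mathcal{G}_0(H)$, then $m$ kills $K_i(\CC)$ for all $i<-d$.
\end{enumerate}
\end{thm}

For example, let a finite group $G$ act on a Noetherian affine scheme of dimension $d$ over a field of characteristic $p$, which may divide $|G|$. By (b) and Brauer's theorem \cite[Theorem 35]{Serre}, the $K$-groups of equivariant vector bundles in degrees below $-d$ are killed by the $p$-part of $|G|$.

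\subsection{Weibel's conjecture}\label{PIIntro}
Weibel \cite{W} conjectured that a commutative Noetherian ring of dimension $d$ has no $K$-theory below degree $-d$, and that its $K$-theory in degree $-d$ is unchanged by polynomial extensions. Theorem \ref{MainIntro} is a consequence of a noncommutative version of this statement.

Write $\dim R$ for the supremum of the lengths of chains of prime ideals in a ring $R$, and define the \emph{valuative dimension} of $R$ to be
\[v(R)=\sup_{l\geq 0}\,\bigl(\dim R[x_1,\ldots,x_l]-l\bigr).\]
For commutative rings this is Jaffard's invariant of the same name. If $R$ is a PI ring which is right Noetherian or affine over a field, then $v(R)=\dim R$; and $v(R)\leq\GK R$ for every PI algebra over a field (\ref{Examples}). Our main result is the following.

\begin{thm} Let $R$ be a PI ring with $v(R)\leq d$, where $d\geq 0$. Then
\begin{enumerate}[{(}a{)}]
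\item $K_{-n}(R)=0$ for all $n>d$, and
\item $K_{-n}(R)\to K_{-n}(R[y_1,\ldots,y_r])$ is bijective for all $n\geq d$ and all $r\geq 0$.
\end{enumerate}
\end{thm}

In particular the theorem holds for every module-finite algebra over a commutative Noetherian ring of dimension $d$. It is proved in (\ref{PfMain}), and Theorem \ref{MainIntro} is deduced in (\ref{PfHopf}).

\subsection{Earlier work}
Weibel's conjecture was proved for schemes essentially of finite type over a field of characteristic zero in \cite{CHSW}, for homotopy $K$-theory by Kerz and Strunk \cite{KS}, and in general by Kerz, Strunk and Tamme \cite{KST}. Kelly, Saito and Tamme \cite{KeST} extended the vanishing statement to non-Noetherian schemes of finite valuative dimension. So the commutative case of Theorem \ref{PIIntro} is essentially known.

On the noncommutative side, orders over Dedekind domains were treated by Bass \cite{Bass} and Carter \cite{Car}. In higher dimensions the closest result we know is due to Stapleton \cite{St}, who proved the conjecture for Azumaya algebras and, more generally, for smooth proper connective dg-algebras over a Noetherian scheme. Tame stacks are treated in \cite{HK} and \cite{BKRS}. These results do not apply to a general order over a ring of dimension at least two, to wildly ramified crossed products, or to rings that are not finite over their centres. To our knowledge Theorem \ref{PIIntro} is new in each of these cases.

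The proofs in \cite{KST} and \cite{St} kill a negative class by flattening a module on a blow-up. Flattening over the centre does not give a module finite projective dimension over a ramified order, so we proceed differently. We use Zorn's Lemma to enlarge the ring as far as possible without killing the class. We then show that the centre of the enlarged ring is a valuation ring of rank at most one, over which a direct computation is possible.

Several ingredients are borrowed. The split injectivity in (\ref{Blow}) is the simplest case of the formula for derived blow-ups in \cite{KST}, and we express it through the endomorphism ring of $\OO\oplus\OO(1)$, as in \cite{VdB}. Valuation rings are used as test objects in \cite{KeST}, and (\ref{Chain}) is a noncommutative form of a known fact about them \cite{KM}. The ring in (\ref{Boundary}) is the boundary of Coquand, Lombardi and Roy \cite{CLR}. The conductor squares in (\ref{Orders}) follow the classical treatment of orders in \cite{Bass}.

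\subsection{Relaxing the assumptions}
The bound in Theorem \ref{PIIntro}(a) cannot be improved: for $d\geq 1$ and a field $k$, the ring
\[k[x_0,\ldots,x_{d+1}]/(x_0+\cdots+x_{d+1}-1,\;x_0x_1\cdots x_{d+1})\]
has dimension $d$ and nonzero $K_{-d}$ \cite{DW}. Our results say nothing about the Cartan map in degrees $i\geq 0$, which are the subject of the question in \cite[\S 1.3]{AW}.

The polynomial identity supplies us with central elements, and we do not know whether it can be dispensed with.

\begin{quest} Let $R$ be any Noetherian ring of Krull dimension $d$, in the sense of Gabriel and Rentschler. Is $K_{-n}(R)=0$ for all $n>d$?
\end{quest}

\subsection{Conventions}
Rings have an identity element, ideals are two-sided, modules are right modules, and adjoined variables are central. A PI ring is a ring satisfying a monic polynomial identity with integer coefficients \cite[\S 13.1]{MCR}. The class of PI rings is closed under subrings, factor rings, polynomial extensions and central localisations. We put $v(0)=-1$; every nonzero ring has $v(R)\geq 0$.

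\section{PI rings}

\subsection{Structure theory}\label{Structure}
We need four classical theorems, due respectively to Rowen, Posner and Rowen, Razmyslov and Schelter, and Shirshov. They may be found in \cite[13.6.4, 13.6.5, 13.9.6, 13.8.9]{MCR}. We say that $R$ is \emph{locally finite} over a central subring $C$ if every finite subset of $R$ lies in a $C$-subalgebra that is finitely generated as a $C$-module.

\begin{thm} Let $R$ be a PI ring.
\begin{enumerate}[{(}a{)}]
\item If $R$ is semiprime, every nonzero ideal contains a nonzero central element.
\item If $R$ is prime with centre $Z$, and $K$ is the field of fractions of $Z$, then $R$ embeds in $Q=R\otimes_ZK$, which is a finite dimensional central simple $K$-algebra.
\item In the situation of (b), let $T\subseteq K$ be the subring generated by the coefficients of the characteristic polynomials of the elements of $R$, acting on $Q$ by left multiplication. Then $R$ and $RT$ have a nonzero ideal in common.
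\item If every element of $R$ is integral over a central subring $C$, then $R$ is locally finite over $C$.
\end{enumerate}
\end{thm}

When $R$ is prime we keep the notation $Z,K,Q$ of (b). A \emph{central overring} of $R$ is a subring of $Q$ of the form $R'=RC$, where $C$ is a subring of $K$. It is again a prime PI ring, with centre $R'\cap K$ and with the same $K$ and $Q$.

\subsection{Valuative dimension}\label{Dim}
Note that if a ring is generated by a subring $R$ together with central elements, then each of its prime ideals meets $R$ in a prime ideal.

\begin{lem} Let $R$ be a ring with $v(R)\leq d$, where $d\geq 0$, and let $I$ be an ideal.
\begin{enumerate}[{(}a{)}]
\item $v(R/I)\leq d$ and $v(R[x])\leq d+1$.
\item If no minimal prime of $R$ contains $I$, then $v(R/I)\leq d-1$.
\item If $R$ is a prime PI ring and $R'$ is a central overring, then $v(R')\leq d$.
\end{enumerate}
\end{lem}
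\begin{proof}
Part (a) is immediate from the definition. Write $\mathbf{x}$ for $x_1,\ldots,x_l$.

(b) Take a chain of primes of $R[\mathbf{x}]$ whose least member $P_0$ contains $I$. The prime $P_0\cap R$ contains a minimal prime $P$ of $R$. Then $P[\mathbf{x}]$ is a prime contained in $P_0$, and it differs from $P_0$ because $I\not\subseteq P$. So the chain can be lengthened.

(c) A finite chain of primes of $R'[\mathbf{x}]$ contracts to a chain of the same length in $R[t_1,\ldots,t_s][\mathbf{x}]$ for suitable $t_1,\ldots,t_s\in R'\cap K$. By induction on $s$ we may assume that $R'=R[t]$, where $t=f/g$ with $f,g\in Z$. Then $R'$ is the factor of the prime ring $R[x]$ by an ideal containing $gx-f\neq 0$. Now apply (a) and (b).
\end{proof}

\subsection{Locally finite algebras}\label{LocFin}
\begin{lem} If a PI ring $R$ is locally finite over a central subring $C$, then $v(R)=v(C)$.
\end{lem}
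\begin{proof}
The hypothesis passes to polynomial rings, so it suffices to show that $\dim R=\dim C$.

Let $P\subsetneq P'$ be primes of $R$. By Theorem \ref{Structure}(a), $P'/P$ contains a nonzero central element $z$ of $R/P$, which is not a zero-divisor. A monic equation of least degree for $z$ over $C/(P\cap C)$ therefore has a nonzero constant term, and this term lies in $P'/P$. Hence $P\cap C\subsetneq P'\cap C$, and $\dim R\leq\dim C$.

Conversely, let $\pp$ be a prime of $C$ and let $I$ be an ideal of $R$ with $I\cap C\subseteq\pp$. We claim that $(I+\pp R)\cap C=\pp$. We may factor out $I$. If $c\in C\cap\pp R$, then $cA\subseteq\pp A$ for some subalgebra $A$ that is finite over $C$, and the determinant trick gives $c\in\pp$. This proves the claim. An ideal which contains $I+\pp R$ and is maximal subject to missing $C\setminus\pp$ is prime and lies over $\pp$. Starting with $I=0$, we can thus lift any finite chain of primes from $C$ to $R$.
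\end{proof}

\subsection{Boundaries}\label{Boundary}
A commutative ring $C$ satisfies $v(C)\leq d$ if and only if, for every prime $\pp$, every valuation ring between $C/\pp$ and its field of fractions has rank at most $d$ \cite[\S 30]{Gil}.

\begin{lem} Let $C$ be a commutative ring with $v(C)\leq d$, where $d\geq 0$. Let $s\in C$ and $\Sigma=1+sC$. Then $v(\Sigma^{-1}C[s^{-1}])\leq d-1$.
\end{lem}
\begin{proof}
Let $\pp$ be a prime of $C$, and let $V$ be a valuation ring of the field of fractions of $C/\pp$ which contains $C/\pp$ and in which $s$ and the elements of $\Sigma$ are units. We must show that $V$ has rank at most $d-1$.

Let $\kappa$ be the residue field of $V$ and let $\overline{C}$ be the image of $C$ in $\kappa$. The image of $s$ is nonzero. It is not a unit of $\overline{C}$, since no element of $\Sigma$ vanishes in $\kappa$. So there is a valuation ring $\overline{V}\supseteq\overline{C}$ of $\kappa$ in which $s$ is not a unit, and $\overline{V}\neq\kappa$. The preimage of $\overline{V}$ in $V$ is a valuation ring containing $C/\pp$ whose rank is the sum of the ranks of $V$ and $\overline{V}$. This sum is at most $d$.
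\end{proof}

\subsection{Noetherian and affine rings}\label{Examples}
Write $\Kdim$ for the right Krull dimension of Gabriel and Rentschler.

\begin{prop} Let $R$ be a nonzero PI ring.
\begin{enumerate}[{(}a{)}]
\item If $R$ is right Noetherian and $\dim R$ is finite, then $v(R)=\dim R=\Kdim R$.
\item If $R$ is an algebra over a field then $v(R)\leq\GK R$. If $R$ is moreover affine, then $v(R)=\dim R$.
\end{enumerate}
\end{prop}
\begin{proof}
Clearly $\dim R\leq v(R)$.

(a) We have $\dim R[x_1,\ldots,x_l]\leq\Kdim R[x_1,\ldots,x_l]=\Kdim R+l$ by \cite[6.4.5, 6.5.4]{MCR}, and $\Kdim R=\dim R$ by \cite[6.4.8, 13.6.6]{MCR}.

(b) We have $\dim R[x_1,\ldots,x_l]\leq\GK R[x_1,\ldots,x_l]=\GK R+l$ by \cite[\S 8.2, 8.3.6]{MCR}. Now $v(R)$ is the supremum of the $v(R/P)$ over the primes $P$, and $\GK R/P=\dim R/P$ when $R$ is affine \cite[13.10.6]{MCR}.
\end{proof}

\section{$K$-theory}

\subsection{The functors $F_n$}\label{Fn}
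For $n\geq 1$, Bass's group $K_{-n}(R)$ is the cokernel of
\[K_{1-n}(R[t])\oplus K_{1-n}(R[t^{-1}])\to K_{1-n}(R[t,t^{-1}]).\]
To treat both parts of Theorem \ref{PIIntro} at once, fix $r\geq 0$, write $\mathbf{y}$ for $y_1,\ldots,y_r$, and put
\[F_n(R)=K_{-n}(R)\oplus\ker\bigl(K_{1-n}(R[\mathbf{y}])\to K_{1-n}(R)\bigr)\qquad(n\geq 0),\]
where the map sends each $y_j$ to $0$. This map is naturally split. The theorem then says that $F_n(R)=0$ whenever $R$ is a PI ring and $n>v(R)$.

For $n\geq 1$ the group $F_n(R)$ is obtained, by taking natural cokernels and split kernels, from the groups $K_0(R\otimes_{\ZZ}L)$, where $L$ runs over the rings
\[\ZZ[t_1^{\pm1},\ldots,t_a^{\pm 1},x_1,\ldots,x_b].\]
So the following properties are inherited from $K_0$; see \cite[Chapter XII]{Bass}.

\begin{lem} Let $n\geq 1$. The functor $F_n$ is Morita invariant and commutes with finite products and filtered colimits. If $I$ is a locally nilpotent ideal of $R$, then $F_n(R)\to F_n(R/I)$ is bijective.
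\end{lem}

We say that $\gamma\in F_n(R)$ \emph{dies} in an $R$-ring $R'$ if its image in $F_n(R')$ is zero.

\subsection{Mayer-Vietoris sequences}\label{MV}
Call a commutative square of rings
\[\begin{CD} A @>>> B\\ @VVV @VVV\\ A' @>>> B'\end{CD}\]
\emph{exact} if $0\to A\to A'\oplus B\to B'\to 0$ is exact and $A\to A'$ is an epimorphism in the category of rings. Examples are the \emph{Milnor squares}, in which an ideal $I$ of $A$ maps bijectively to an ideal of $B$, and $A'=A/I$, $B'=B/I$. In particular, two ideals $I,J$ of a ring $R$ give a Milnor square with corners $R/(I\cap J)$, $R/I$, $R/J$ and $R/(I+J)$.

We use the lowest case of a theorem of Land and Tamme \cite[Theorem 2.4]{LT}, which extends the classical sequence of Milnor and Bass.

\begin{thm} Suppose that $0\to A\to A'\oplus B\to B'\to 0$ is exact and that the multiplication $A'\otimes_AB\to B'$ is bijective. Then for all $i\leq 0$ there is a natural exact sequence
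\[K_{i+1}(B')\to K_i(A)\to K_i(A')\oplus K_i(B)\to K_i(B').\]
\end{thm}

\begin{cor} For every exact square and every $n\geq 1$ there is an exact sequence
\[F_{n-1}(B')\to F_n(A)\to F_n(A')\oplus F_n(B)\to F_n(B').\]
\end{cor}
\begin{proof}
Since $A\to A'$ is an epimorphism, $A'\otimes_AN=N$ for every left $A'$-module $N$. Applying $A'\otimes_A-$ to the short exact sequence gives an exact sequence
\[A'\to A'\oplus(A'\otimes_AB)\to B'\to 0,\]
in which the first component of the first map is the identity. So $A'\otimes_AB\to B'$ is bijective. The square remains exact when we adjoin $\mathbf{y}$, and the result follows from the Theorem and the natural splitting in (\ref{Fn}).
\end{proof}

\subsection{Chain domains}\label{Chain}
A \emph{chain domain} is a domain $\OO$ whose right ideals are totally ordered by inclusion. It is a local ring, and its finitely generated right ideals are principal. Hence finitely generated submodules of free $\OO$-modules are free.

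\begin{prop} If $\OO$ is a chain domain, then $F_n(\OO)=0$ for all $n\geq 1$.
\end{prop}
\begin{proof}
By (\ref{Fn}) it is enough to show that $K_0(\OO\otimes_{\ZZ}L)$ is generated by the free module, for every ring $L$ considered there.

Let $S=\OO[z_0,\ldots,z_e]$, graded by degree. Let $\mm$ be the maximal ideal of $\OO$, and use a bar for reduction modulo $\mm$. Then $\overline{S}$ is a polynomial ring over a division ring, so it is Noetherian of global dimension $e+1$.

Let $M$ be a finitely generated graded submodule of a graded free $S$-module. Each component $M_j$ is finitely generated, hence free, over $\OO$. Choose an exact sequence $0\to N\to P\to M\to 0$ with $P$ graded free of finite rank. It splits over $\OO$ in each degree. So each $N_j$ is finitely generated over $\OO$, and $\overline{N}$ embeds in $\overline{P}$. Thus $\overline{N}$ is finitely generated over $\overline{S}$, and Nakayama's Lemma, applied in each degree, shows that $N$ is finitely generated over $S$.

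Repeating this gives a resolution of $M$ by graded free modules of finite rank which remains exact modulo $\mm$. The $(e+1)$-st syzygy $N'$ has $\overline{N'}$ graded projective, hence graded free. Lifting a homogeneous basis gives a map from a graded free module to $N'$. In each degree this is a map of free $\OO$-modules of finite rank which is bijective modulo $\mm$, so it is bijective. Hence $M$ has a finite resolution by graded free modules of finite rank.

Now take $e=a+b$. The ring $\OO\otimes_{\ZZ}L$ is the degree zero part of $S[(z_0\cdots z_a)^{-1}]$. Inverting $z_0\cdots z_a$ and taking the part of degree zero is an exact functor, which sends graded free modules to free modules. By clearing denominators, every finitely generated submodule of a free $\OO\otimes_{\ZZ}L$-module comes from a module $M$ as above. So every finitely generated projective $\OO\otimes_{\ZZ}L$-module has a finite free resolution.
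\end{proof}

\begin{cor} If $R$ is Artinian, then $F_n(R)=0$ for all $n\geq 1$.
\end{cor}
\begin{proof} Division rings are chain domains. Now use Lemma \ref{Fn}.
\end{proof}

\subsection{Orders over valuation rings of rank one}\label{Orders}
\begin{prop} Let $V$ be a valuation ring of rank one with field of fractions $K$, and let $Q$ be a finite dimensional central simple $K$-algebra. Let $A$ be a $V$-subalgebra of $Q$ which is finitely generated as a $V$-module and spans $Q$. Then $F_n(A)=0$ for all $n\geq 2$.
\end{prop}
\begin{proof}
The ring $V$ is the unit ball of an absolute value on $K$. Let $\widehat{K}$ be the completion, with valuation ring $\widehat{V}$ and maximal ideal $\mm$. Put $\widehat{A}=A\otimes_V\widehat{V}$ and $\widehat{Q}=Q\otimes_K\widehat{K}$. The sequence $0\to V\to K\oplus\widehat{V}\to\widehat{K}\to 0$ is exact, $A$ is a free $V$-module, and $A\to Q$ is a localisation. So $A,Q,\widehat{A},\widehat{Q}$ form an exact square. By Corollaries \ref{MV} and \ref{Chain}, $F_n(A)$ embeds in $F_n(\widehat{A})$.

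Write $\widehat{Q}=M_q(D)$, where $D$ is a division algebra. As $\widehat{K}$ is complete, its absolute value extends to $D$ \cite[Chapter 1]{TW}. The unit ball $\OO$ of $D$ is a chain domain. Put $M=M_q(\OO)$. Both $\widehat{A}$ and $M$ are unit balls for norms on the finite dimensional $\widehat{K}$-space $\widehat{Q}$, and any two such norms are equivalent. So there is a nonzero $\pi\in\mm$ with $\pi\widehat{A}\subseteq M$ and $\pi M\subseteq\widehat{A}$. Put $B=\widehat{A}\cap M$. Then $\pi\widehat{A}$ is a common ideal of $B$ and $\widehat{A}$, and $\pi M$ is a common ideal of $B$ and $M$.

Let $E$ be any $\widehat{V}$-subalgebra of $\widehat{Q}$, and let $I$ be an ideal of $E$ containing $\pi$. We claim that $F_j(E/I)=0$ for all $j\geq 1$. Any linear relation over $\widehat{K}$ can be scaled so that its coefficients lie in $\widehat{V}$ and one of them is a unit. Hence $E/\mm E$ is finite dimensional over $\widehat{V}/\mm$. Every element of $\mm$ has a power in $\pi\widehat{V}$, so $\mm$ generates a locally nilpotent ideal of $E/I$. The claim follows from Lemma \ref{Fn} and Corollary \ref{Chain}.

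Since $n-1\geq 1$, the two Milnor squares now give
\[F_n(\widehat{A})\cong F_n(B)\cong F_n(M)\cong F_n(\OO),\]
and the last group is zero by Proposition \ref{Chain}.
\end{proof}

\subsection{Blowing up two elements}\label{Blow}
Let $R$ be a ring with centre $Z$, and let $f,g\in Z$ be non-zero-divisors in $R$. Put $h=gX-f$ and
\[U=R[X]/(h),\qquad V=R[X^{-1}]/(X^{-1}h),\qquad W=R[X,X^{-1}]/(h).\]
Let $\Sigma=1+X^{-1}Z[X^{-1}]$, and put $V'=\Sigma^{-1}V$ and $W'=\Sigma^{-1}W$. The following result is the key step.

\begin{prop} Let $n\geq 1$ and suppose that $F_{n-1}(W')=0$. Then the map $F_n(R)\to F_n(U)\oplus F_n(V)$ is injective.
\end{prop}
\begin{proof}
For $j\in\ZZ$ consider the two-term complexes
\begin{align*}
D_j&:\quad R[X]\oplus R[X^{-1}]\to R[X,X^{-1}],\\
E_j&:\quad U\oplus V\to W,\\
E'_j&:\quad U\oplus V'\to W',
\end{align*}
each with differential $(a,b)\mapsto a-X^jb$. For $j\geq -1$ the differential of $D_j$ is onto, and its kernel is isomorphic to $R\oplus RX\oplus\cdots\oplus RX^j$, which is zero for $j=-1$. Multiplication by $h$ on $R[X]$ and $R[X,X^{-1}]$, and by $X^{-1}h$ on $R[X^{-1}]$, is an injective chain map $D_{j-1}\to D_j$ with cokernel $E_j$. Hence the differential of $E_j$ is onto for $j\geq-1$, and
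\[\ker E_0=R,\qquad\ker E_1\cong(R\oplus RX)/Rh.\]
The kernel and cokernel of $V\to W$ are $X^{-1}$-power torsion, so the elements of $\Sigma$ act bijectively on them. Therefore $E_j\to E'_j$ is a quasi-isomorphism, and the same statements hold for $E'_j$.

Let $\delta=\diag(1,X)$, and define a ring $\Lambda$ by the pullback square
\[\begin{CD} \Lambda @>>> M_2(V')\\ @VVV @VV{Y\mapsto\delta Y\delta^{-1}}V\\ M_2(U) @>>> M_2(W').\end{CD}\]
In the $(i,j)$ entry, the difference of the two maps to $M_2(W')$ is the differential of $E'_{i-j}$. So this difference is onto, and $\Lambda_{ij}=\ker E'_{i-j}$.

We check that $\Lambda\to M_2(U)$ is an epimorphism. Its image contains the scalar matrices $R$, the matrix units $e_{11},e_{22},e_{21}$, and $Xe_{21}$. If two ring homomorphisms $\alpha,\beta$ out of $M_2(U)$ agree on this image, then
\[\alpha(e_{12})=\alpha(e_{12})\beta(e_{21})\beta(e_{12})=\alpha(e_{11})\beta(e_{12})=\beta(e_{12}).\]
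The listed elements and $e_{12}$ generate $M_2(U)$, so $\alpha=\beta$. Thus the square is exact. By Corollary \ref{MV} and the hypothesis, $F_n(\Lambda)$ embeds in $F_n(U)\oplus F_n(V')$.

Let $e=e_{11}\in\Lambda$, so that $e\Lambda e=R$. The functor $P\mapsto P\otimes_Re\Lambda$ induces a map $\iota:K_0(R)\to K_0(\Lambda)$. The $R$-module $\Lambda e\cong R\oplus(R\oplus RX)/Rh$ has a resolution of length one by free modules of finite rank. Hence the exact functor $N\mapsto Ne$ induces a map $K_0(\Lambda)\to K_0(R)$, which is left inverse to $\iota$. The resolution remains exact after tensoring over $\ZZ$ with any of the rings $L$ of (\ref{Fn}), so both maps are defined for $R\otimes_{\ZZ}L$ and are natural in $L$. We obtain a split injection $F_n(R)\to F_n(\Lambda)$.

The composite $F_n(R)\to F_n(\Lambda)\to F_n(U)\oplus F_n(V')$ is therefore injective. It is the map induced by $R\to U$ and $R\to V'$, so it factors through $F_n(U)\oplus F_n(V)$.
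\end{proof}

\section{The vanishing theorem}

\subsection{The inductive hypothesis}\label{Ind}
We prove by induction on $d$ that $F_n(R)=0$ for all PI rings $R$ with $v(R)\leq d$ and all $n>d$. If $d=-1$ then $R=0$ and there is nothing to prove. Until the end of (\ref{PfMain}) we fix $n>d\geq 0$ and assume the statement for $d-1$. Thus
\begin{equation}\tag{$\ast$}
F_{n-1}(R)=F_n(R)=0\quad\text{for every PI ring $R$ with }v(R)\leq d-1.
\end{equation}

\begin{lem} Let $R$ be a prime PI ring with $v(R)\leq d$, and let $R'$ be a central overring. If $R$ and $R'$ have a nonzero ideal $I$ in common, then $F_n(R)\to F_n(R')$ is injective.
\end{lem}
\begin{proof} By Lemma \ref{Dim}(b) and (c), $R/I$ and $R'/I$ have valuative dimension at most $d-1$. So $F_{n-1}(R'/I)=F_n(R/I)=0$ by $(\ast)$. Apply Corollary \ref{MV}.
\end{proof}

\subsection{Reduction to prime rings}\label{Prime}
\begin{lem} Let $R$ be a PI ring with $v(R)\leq d$, and let $0\neq\gamma\in F_n(R)$. Then there is a prime ideal $P$ such that $\gamma$ does not die in $R/P$.
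\end{lem}
\begin{proof}
Since $F_n$ commutes with filtered colimits, Zorn's Lemma gives an ideal $I$ which is maximal such that $\gamma$ does not die in $R/I$. Replace $R$ by $R/I$. Then $R\neq 0$, and $\gamma$ dies in every proper factor ring. By Lemma \ref{Fn}, $R$ is semiprime. We show that it is prime.

Suppose that $J_1J_2=0$ for nonzero ideals $J_1,J_2$. By Theorem \ref{Structure}(a) there is a nonzero central element $a\in J_1$. The ideals $aR$ and $\ann(a)\supseteq J_2$ are nonzero. Their intersection has square zero, so it is zero.

We claim that no minimal prime $P$ contains $J=aR+\ann(a)$. Suppose that one does, and let
\[\Omega=\{a^jx:j\geq 0,\ x\in R\setminus P\}.\]
If $a^jx=0$ with $j\geq 1$, then $ax$ generates a nilpotent ideal, so $x\in\ann(a)\subseteq P$. Hence $0\notin\Omega$. Since $P$ is prime and $a$ is central, $uRu'$ meets $\Omega$ for all $u,u'\in\Omega$. So an ideal which is maximal subject to missing $\Omega$ is prime. It lies in $P$ and does not contain $a$, contrary to the minimality of $P$.

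By Lemma \ref{Dim}(b) and $(\ast)$ we have $F_{n-1}(R/J)=0$. The Milnor square of the ideals $aR$ and $\ann(a)$ shows that $F_n(R)$ embeds in $F_n(R/aR)\oplus F_n(R/\ann(a))$. But $\gamma$ dies in both of these factor rings, which is a contradiction.
\end{proof}

\subsection{Adjoining an element or its inverse}\label{Laurent}
\begin{prop} Let $R$ be a prime PI ring with $v(R)\leq d$ which is locally finite over its centre $Z$, and let $0\neq t\in K$. If $\gamma\in F_n(R)$ dies in both $R[t]$ and $R[t^{-1}]$, then $\gamma=0$.
\end{prop}
\begin{proof}
Write $t=f/g$ with $f,g\in Z$, and use the notation of (\ref{Blow}).

We first show that $\gamma$ dies in $U$. Since $U[g^{-1}]=R[g^{-1}]$, the kernel $\tau$ of the surjection $U\to R[t]$ sending $X$ to $t$ consists of the elements killed by a power of $g$. The ideal $\tau\cap gU$ is locally nilpotent: if finitely many of its elements are killed by $g^j$, then any product of $j+1$ of them is zero. So Lemma \ref{Fn} and the Milnor square of $\tau$ and $gU$ give an exact sequence
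\[F_{n-1}\bigl(R[t]/gR[t]\bigr)\to F_n(U)\to F_n(R[t])\oplus F_n(U/gU).\]
The group on the left is zero by Lemma \ref{Dim} and $(\ast)$. The map $R\to U/gU$ factors through $R/gR$, and $F_n(R/gR)=0$ for the same reason. As $\gamma$ dies in $R[t]$, it dies in $U$. Exchanging $f$ and $g$ shows that it also dies in $V$.

Next let $C=Z[X^{-1}]/(g-fX^{-1})$ and let $s\in C$ be the image of $X^{-1}$. We have $v(Z)\leq d$ by Lemma \ref{LocFin}, and so $v(C)\leq d$ by Lemma \ref{Dim}(a) and (b). The PI ring $W'$ is locally finite over the image of $(1+sC)^{-1}C[s^{-1}]$. Hence $v(W')\leq d-1$ by Lemmas \ref{Boundary} and \ref{LocFin}, and $F_{n-1}(W')=0$ by $(\ast)$. Proposition \ref{Blow} now gives $\gamma=0$.
\end{proof}

\subsection{Proof of Theorem \ref{PIIntro}}\label{PfMain}
Suppose that $R$ is a PI ring with $v(R)\leq d$ and that $0\neq\gamma\in F_n(R)$. By Lemma \ref{Prime} we may assume that $R$ is prime. A union of a chain of central overrings is a central overring. So Zorn's Lemma gives a central overring which is maximal among those in which $\gamma$ does not die. By Lemma \ref{Dim}(c) we may replace $R$ by this ring. Thus $\gamma\neq 0$, but $\gamma$ dies in every central overring other than $R$. Recall that $Z=R\cap K$.

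By Theorem \ref{Structure}(c) and Lemma \ref{Ind}, $\gamma$ does not die in $RT$. So $RT=R$, which means that $T\subseteq Z$. By the Cayley-Hamilton Theorem every element of $R$ is integral over $Z$. Hence $R$ is locally finite over $Z$ by Theorem \ref{Structure}(d).

Let $0\neq t\in K$. By Proposition \ref{Laurent}, $\gamma$ survives in at least one of $R[t]$ and $R[t^{-1}]$, so $t\in Z$ or $t^{-1}\in Z$. Thus $Z$ is a valuation ring of $K$.

Let $\pp$ be a nonzero prime of $Z$. Since $Z$ is a valuation ring we have $\pp Z_{\pp}=\pp$, so $\pp R$ is a common nonzero ideal of $R$ and $RZ_{\pp}$. Lemma \ref{Ind} forces $Z_{\pp}=Z$, so $\pp$ is maximal. Therefore $Z$ has rank at most one.

If $Z=K$ then $R=Q$ is Artinian, and $\gamma=0$ by Corollary \ref{Chain}. Otherwise $Z$ has rank one. Then $d\geq v(Z)=1$ by Lemma \ref{LocFin}, so $n\geq 2$. The ring $R$ is a directed union of $Z$-subalgebras which are finitely generated as $Z$-modules and span $Q$. By Proposition \ref{Orders} the functor $F_n$ vanishes on each of them, so again $\gamma=0$.

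This contradiction completes the induction. The number $r$ in (\ref{Fn}) was arbitrary, so both parts of the theorem follow. \qed

\subsection{Proof of Theorem \ref{MainIntro}}\label{PfHopf}
In both cases $A$ is finitely generated as a right $B$-module. This is clear for a crossed product, and for a Hopf-Galois extension it is the theorem of Kreimer and Takeuchi; see \cite[\S 2.2]{AW}. So $A$ is a right Noetherian PI ring with $\Kdim A\leq\Kdim B=d$, by \cite[6.5.3, 13.4.9]{MCR}. Part (a) follows from Proposition \ref{Examples}(a) and Theorem \ref{PIIntro}.

For (b) we use the twisting argument of \cite{AW}, with the negative $K$-groups of exact categories defined in \cite{Sch}. Each finite dimensional $H$-module $Y$ gives an exact functor $-\otimes Y$ from $\CC$ to itself. It is isomorphic to the identity if $Y$ is the trivial module, and it takes values in the finitely generated projective $A$-modules if $Y$ is projective \cite[\S\S 2.4, 3.4]{AW}. These facts do not require $B$ to be regular.

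By the additivity theorem \cite{Sch}, the endomorphism of $K_i(\CC)$ induced by $-\otimes Y$ depends only on the class of $Y$ in $\mathcal{G}_0(H)$, and does so additively. Choose projective $H$-modules $Y,Y'$ such that $[Y]-[Y']$ is $m$ times the class of the trivial module. Then multiplication by $m$ on $K_i(\CC)$ is the difference of two maps which factor through $K_i(A)$. For $i<-d$ this group is zero by (a). \qed

\begin{thebibliography}{99}
\bibitem{AW} K. Ardakov, S. J. Wadsley, \emph{On the Cartan map for crossed products and Hopf-Galois extensions}, Algebr. Represent. Theory \textbf{13} (2010), 33--41.
\bibitem{BKRS} T. Bachmann, A. A. Khan, C. Ravi, V. Sosnilo, \emph{Categorical Milnor squares and $K$-theory of algebraic stacks}, Selecta Math. \textbf{28} (2022).
\bibitem{Bass} H. Bass, \emph{Algebraic $K$-theory}, Benjamin (1968).
\bibitem{Car} D. W. Carter, \emph{Localization in lower algebraic $K$-theory}, Comm. Algebra \textbf{8} (1980), 603--622.
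\bibitem{CLR} T. Coquand, H. Lombardi, M.-F. Roy, \emph{An elementary characterization of Krull dimension}, in: From sets and types to topology and analysis, Oxford University Press (2005).
\bibitem{CHSW} G. Corti\~nas, C. Haesemeyer, M. Schlichting, C. Weibel, \emph{Cyclic homology, cdh-cohomology and negative $K$-theory}, Ann. of Math. \textbf{167} (2008), 549--573.
\bibitem{DW} B. H. Dayton, C. A. Weibel, \emph{$K$-theory of hyperplanes}, Trans. Amer. Math. Soc. \textbf{257} (1980), 119--141.
\bibitem{Gil} R. Gilmer, \emph{Multiplicative ideal theory}, Marcel Dekker (1972).
\bibitem{HK} M. Hoyois, A. Krishna, \emph{Vanishing theorems for the negative $K$-theory of stacks}, Ann. K-Theory \textbf{4} (2019), 439--472.
\bibitem{KM} S. Kelly, M. Morrow, \emph{$K$-theory of valuation rings}, Compos. Math. \textbf{157} (2021), 1121--1142.
\bibitem{KeST} S. Kelly, S. Saito, G. Tamme, \emph{On pro-cdh descent on derived schemes}, preprint (2024).
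\bibitem{KS} M. Kerz, F. Strunk, \emph{On the vanishing of negative homotopy $K$-theory}, J. Pure Appl. Algebra \textbf{221} (2017), 1641--1644.
\bibitem{KST} M. Kerz, F. Strunk, G. Tamme, \emph{Algebraic $K$-theory and descent for blow-ups}, Invent. Math. \textbf{211} (2018), 523--577.
\bibitem{LT} M. Land, G. Tamme, \emph{On the $K$-theory of pullbacks}, Ann. of Math. \textbf{190} (2019), 877--930.
\bibitem{MCR} J. C. McConnell, J. C. Robson, \emph{Noncommutative Noetherian rings}, revised edition, Graduate Studies in Mathematics \textbf{30}, AMS (2001).
\bibitem{Sch} M. Schlichting, \emph{Negative $K$-theory of derived categories}, Math. Z. \textbf{253} (2006), 97--134.
\bibitem{Serre} J.-P. Serre, \emph{Linear representations of finite groups}, Graduate Texts in Mathematics \textbf{42}, Springer (1977).
\bibitem{St} J. Stapleton, \emph{Weibel's conjecture for twisted $K$-theory}, Ann. K-Theory \textbf{5} (2020), 621--637.
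\bibitem{TW} J.-P. Tignol, A. R. Wadsworth, \emph{Value functions on simple algebras, and associated graded rings}, Springer (2015).
\bibitem{VdB} M. Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. \textbf{122} (2004), 423--455.
\bibitem{W} C. A. Weibel, \emph{$K$-theory and analytic isomorphisms}, Invent. Math. \textbf{61} (1980), 177--197.
\end{thebibliography}
\end{document}
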